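# Viscous vortex dipoles and rings up to the diffusive time, uniformly in the Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes flows generated by two opposite point vortices in ℝ² and by a circular vortex filament in ℝ³. We prove that the vortex cores stay Gaussian, and move at the Helmholtz–Kirchhoff and Kelvin–Saffman speeds respectively, up to a fixed fraction of the diffusive time. All constants are independent of the Reynolds number. The proof uses no approximate solution and no linearized operator. It sharpens the drift-independent estimates of Feng and Šverák until they determine the kinetic energy, and then recovers the solution from its energy.

## 1. Introduction

Let $\Omega=\{x=(r,z):r>0\}$ and $k\in\{0,1\}$. Consider

$$\partial_t\omega+\operatorname{div}(u\omega)=\nu\big(\Delta\omega+k\,\partial_r(\omega/r)\big),\qquad \omega|_{r=0}=0,\qquad \omega|_{t=0}=\Gamma\delta_{(r_0,0)}.\tag{1.1}$$

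Here $\Gamma,\nu,r_0>0$, the operators div and $\Delta$ are planar, and $u$ is given by the Biot–Savart law (2.1).

* For $k=0$, the odd extension of $\omega$ in $r$ is the unique planar Navier–Stokes flow issued from two point vortices $\pm\Gamma$ at distance $2r_0$ [GG]. This is the **dipole**.
* For $k=1$, $\omega$ is the vorticity of the unique axisymmetric swirl-free flow issued from a circular filament [FS, GS1]. This is the **ring**.

Put
$$\mathrm{Re}=\frac\Gamma\nu,\qquad T_{\rm adv}=\frac{r_0^2}{\Gamma},\qquad \varepsilon=\frac{\sqrt{\nu t}}{r_0},\qquad g_t(x)=\frac{e^{-|x|^2/4t}}{4\pi t}.$$
One expects a travelling Gaussian core as long as $\varepsilon\ll1$, that is, up to the diffusive time scale $T_{\rm adv}\mathrm{Re}$. The problem is to prove this uniformly as $\mathrm{Re}\to\infty$.

### Previous results

For general systems of point vortices, Gallay [Ga] proved the Gaussian approximation, with $L^1$ error $O(\varepsilon^2)$, on fixed time intervals. Ceci and Seis [CS] proved concentration for times of order $|\log\nu|$.

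Dolce and Gallay [DG] raised the question whether the approximation holds whenever $\varepsilon\ll1$. For the dipole they proved it for $t\le T_{\rm adv}\mathrm{Re}^{\alpha}$, for each fixed $\alpha<1$ and large Re. They also justified the $\varepsilon^4$ correction to the speed. Their method needs an expansion of order greater than $(3+\alpha)/(1-\alpha)$, so it does not reach $\alpha=1$. It has been extended to other pairs [ZZ] and to vortex crystals [DD].

For the ring, Gallay and Šverák [GS2] obtained the error $O(\varepsilon)$ and the Kelvin–Saffman speed for $t\le T_{\rm adv}\mathrm{Re}^{\alpha}$, with some small $\alpha\in(0,\frac13)$. They conjectured that such an approximation holds with $\alpha$ close to $1$.

### The result

**Theorem.** *There are absolute constants $C,\varepsilon_0>0$ with the following property. For all $\Gamma,\nu,r_0>0$ there is $Z\in C^1(0,\infty)$, with $Z(0+)=0$, such that for $0<t\le\varepsilon_0^2\,T_{\rm adv}\mathrm{Re}$,*

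$$\int_\Omega\big|\omega(r,z,t)-\Gamma g_{\nu t}(r-r_0,z-Z(t))\big|\,dr\,dz\le C\,\Gamma\,\varepsilon^{2-k}.\tag{1.2}$$

*On the same interval the dipole satisfies*
$$\Big|Z'-\frac{\Gamma}{4\pi r_0}\Big|\le C\,\frac{\Gamma+\nu}{r_0}\,\varepsilon^4,\tag{1.3}$$
*and the ring satisfies, with $\gamma$ Euler's constant,*
$$\Big|Z'-\frac{\Gamma}{4\pi r_0}\Big(\log\frac1\varepsilon+\frac32\log2+\frac{\gamma-1}2\Big)\Big|\le C\,\frac{\Gamma+\nu}{r_0}\,\varepsilon^2\log\frac1\varepsilon .\tag{1.4}$$

Estimate (1.2) is trivial for $\varepsilon\ge\varepsilon_0$, so it holds for all $t>0$.

What is new is the endpoint $\alpha=1$ in both problems, and for the ring every exponent beyond the small one of [GS2]. The error in (1.2) has the same order as on the shorter intervals. This answers the question of [DG] for the dipole. It also proves the conjecture of [GS2], with the understanding that the centre $Z$ obeys the speed law up to the error (1.4). The sharper estimates in [DG, GS2] use a corrected centre too. We do not treat general point-vortex systems, and we do not extend the higher-order expansions of those papers.

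### Method

Feng and Šverák [FS] proved existence of the ring at fixed viscosity by combining three things:

1. Nash estimates for $\omega/r$, in which the drift drops out and the axis contributes with a good sign;
2. control of the circulation and the impulse;
3. weighted bounds for the Biot–Savart kernel.

None of these depends on the Reynolds number. We use the first in sharp form: the solution is, up to small errors, no more concentrated than the Gaussian. Hence it dissipates energy no faster than the Gaussian and retains *at least* the Gaussian's energy. The same bound, together with the other two ingredients, shows that it has *at most* the Gaussian's energy. Near equality then forces it to be nearly Gaussian.

We borrow several other ideas. Comparison of mass concentrations is classical [ALT] and was applied to a single point vortex in [GGL]. Energy was used to confine inviscid rings in [BCM, GJZ], and to compute the speed formally in [Sa]. Section 6 adapts the kernel splitting of [YY] and the level-set argument of [MP].

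## 2. Set-up

Rescale so that $r_0=\nu=1$, and divide $\omega$ by the circulation. Then $\varepsilon=\sqrt t$, the initial datum is $\delta_{x_0}$ with $x_0=(1,0)$, and the transport term is $R\operatorname{div}(u\omega)$ with $R=\mathrm{Re}$.

Throughout, $t\le t_0$ for a small absolute constant $t_0$. The constants $c,C$, the symbol $O(\cdot)$, and $o(1)$ as $t\to0$ are uniform in $R$ unless stated otherwise.

### Known facts

The velocity is $u=r^{-k}(-\partial_z\psi,\partial_r\psi)$, where
$$\psi(x)=\frac1{2\pi}\int_\Omega K(x,x')\omega(x')\,dx',\qquad K=(rr')^{k/2}F_k(s),\qquad s=\frac{|x-x'|^2}{rr'},\tag{2.1}$$
$$F_0(s)=\tfrac12\log\Big(1+\frac4s\Big),\qquad F_1(s)=\int_0^\pi\frac{\cos\varphi\,d\varphi}{\sqrt{2(1-\cos\varphi)+s}}.$$
Put $c_0=\log2$ and $c_1=\log8-2$. We have [FS, §2]
$$0\le F_k(s)\le\tfrac12\log_+\tfrac1s+C,\qquad |sF_k'(s)|\le C.\tag{2.2}$$
The classical expansion of the Legendre function $F_1(s)=Q_{1/2}(1+s/2)$ as $s\to0$ gives
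$$F_1(s)=\big(1+\tfrac3{16}s\big)\big(\tfrac12\log\tfrac1s+c_1\big)+O(s),\qquad sF_1'(s)=-\tfrac12+O\big(s\log\tfrac1s\big).\tag{2.3}$$

For $t>0$, the function $\eta=\omega/r^k$ is positive and real analytic in $\Omega$, smooth up to the boundary, and rapidly decreasing with its derivatives. For each fixed $R$ one has [GG, GS1]
$$\omega\le C_R\,g_{2t}(\cdot-x_0),\qquad \|u\|_\infty\le C_Rt^{-1/2},\qquad \lim_{t\to0}\|\omega-g_t(\cdot-x_0)\|_{L^1}=0.\tag{2.4}$$
We use (2.4) only qualitatively, as $t\to0$. The circulation, the impulse and the energy $E=\frac12\int\psi\omega\,dx$ satisfy
$$m:=\int\omega\,dx\le1,\qquad\int r^{k+1}\omega\,dx=1,\qquad E'=-\int r^k\omega^2dx.\tag{2.5}$$

The equation for $\eta$ is
$$\partial_t\eta+R\,u\cdot\nabla\eta=r^{-k}\operatorname{div}(r^k\nabla\eta)+\frac{2k}r\partial_r\eta,\qquad \operatorname{div}(r^ku)=0.\tag{2.6}$$
Multiply by $r^k\Phi'(\eta)$, where $\Phi\ge0$ and $\Phi(0)=0$, and integrate. The drift drops out, and the last term gives $-2k\int\Phi(\eta(0,z))\,dz\le0$. Thus the Nash iteration of [FS, Lemma 3.8] applies to $(\eta-\lambda)_+$ for any $\lambda\ge0$, and gives
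$$\|\eta(t)\|_\infty\le\lambda+C(t-\tau)^{-1-k/2}\int(\eta(\tau)-\lambda)_+\,r^kdx,\qquad0<\tau<t.\tag{2.7}$$
In particular $\|\eta(t)\|_\infty\le Ct^{-1-k/2}$.

### The centre and the core

Fix $0\le q\in C_c^\infty(0,\infty)$ with $q(r)=1+k(r^2-1)/4$ on $[\frac12,2]$. Fix a smooth, odd, nondecreasing $\chi$ with $\chi(z)=z$ on $[-1,1]$, constant on $[2,\infty)$. Define $Z(t)$ by
$$\int q(r)\,\chi(z-Z(t))\,\omega\,dx=0.\tag{2.8}$$
Since $\omega>0$, $Z(t)$ is unique, and it is $C^1$ by the implicit function theorem.

Introduce the coordinates
$$\xi=(y,\zeta)=\Big(\frac{r^{k+1}-1}{k+1},\ z-Z(t)\Big),\qquad d\xi=r^kdx.$$
Let $\rho(\xi)=\eta(x)$, extended by zero to $\mathbb R^2$, so that $\rho\,d\xi=\omega\,dx$. Set
$$L=\log\tfrac1t,\qquad\ell=\sqrt t\,L,\qquad B=\{|\xi|<\ell\},\qquad\rho_c=\rho1_B,\qquad m_c=\int\rho_c,$$
$$a=(a_1,a_2)=\frac1{m_c}\int\xi\rho_c\,d\xi,\qquad f(X)=t\,\rho_c(a+\sqrt tX),\qquad G=g_1.$$
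Thus $f$ is supported in a disc of radius $L$, and $\int Xf\,dX=0$. With $\langle X\rangle=(1+|X|^2)^{1/2}$, our error quantities are
$$n=1-m_c,\qquad j=\int_{B^c}|y|\rho\,d\xi,\qquad\mu=n+j,\qquad\delta=\int\langle X\rangle^4|f-G|\,dX.$$
They are continuous in $t>0$. Note that $n=(1-m)+\int_{B^c}\rho$.

Define the reference energy $E_0$ by
$$W(f)=-\iint\log|X-X'|\,f(X)f(X')\,dX\,dX',\qquad\Lambda=\tfrac12L+c_k,\qquad4\pi E_0=\Lambda+W(G).$$
Since $G*G=g_2$, we have $W(G)=\frac12(\gamma-\log8)$. Also $E_0'=-1/(8\pi t)=-\|g_t\|_2^2$.

**Lemma 1.** *For fixed $R$, as $t\to0$, we have $Z\to0$, $\mu\le C_Rt$, $\delta\to0$ and $E-E_0\to0$.*

*Proof.* All limits here are at fixed $R$. Test the equation with a cutoff $\varphi\in C_c^\infty(\Omega)$, $0\le\varphi\le1$, equal to $1$ near $x_0$. By (2.4), $|\frac d{dt}\int\varphi\omega|\le C_R$, so $1-m\le C_Rt$.

By (2.4), $t\,\omega(x_0+\sqrt tX,t)$ tends to $G$ in $L^1$ and is dominated by a fixed Gaussian. Hence $t^{-1/2}\int q\,\chi(z-\theta\sqrt t)\,\omega\to-\theta$ for each $\theta\in\mathbb R$, and therefore $Z/\sqrt t\to0$. It follows that $\int_{B^c}(1+|y|)\rho\le C_Re^{-cL^2}$, that $a/\sqrt t\to0$, and that $\delta\to0$.

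Finally, $K(x_0+\sqrt tX,x_0+\sqrt tX')-\Lambda\to-\log|X-X'|$. Dominated convergence gives $4\pi E-\Lambda m^2\to W(G)$, and $\Lambda(1-m^2)\to0$. ∎

In Sections 3–6 we assume, for some $T\le t_0$, that
$$\mu(t)\le t^{3/4}\quad\text{and}\quad\delta(t)\le1\qquad\text{for }0<t\le T.\tag{H}$$
By Lemma 1 this holds for some $T=T(R)>0$. Put
$$h=t^{1-k/2},\qquad\sigma=h(\delta+h),\qquad D(t)=\sigma(t)+k\int_0^t(\mu+\sigma)(\tau)\,\frac{d\tau}\tau .$$
Under (H), $t^2\le D\le C\sqrt t$. In particular, $L^pD\le\sqrt D$ for any fixed $p$ if $t_0$ is small.

The impulse identity in (2.5) and the definition (2.8) give
$$m_ca_1=\frac{1-m}{k+1}-\int_{B^c}y\rho,\qquad m_ca_2=-\frac k2\int y\zeta\rho_c+O(\mu).\tag{2.9}$$
So $|a|\le C(\mu+\ell^2)\le\sqrt t$. Using $\delta\le1$, we deduce
$$\int|\xi|^2\rho_c\le Ct,\qquad|a_1|\le C\mu,\qquad|a|\le C(\mu+kt).\tag{2.10}$$
Writing $g^a=g_t(\cdot-a)$, we also have
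$$\int|\xi-a|\,|\rho_c-g^a|\,d\xi\le\sqrt t\,\delta.\tag{2.11}$$

## 3. A uniform pointwise bound

**Lemma 2.** *Under (H), $\|\rho(t)\|_\infty\le C/t$. In particular $f\le C$.*

*Proof.* For $k=0$ this is (2.7). Let $k=1$. For decaying $v\ge0$ we have
$$rv(r,z)\le\int_0^\infty r'|\partial_rv(r',z)|\,dr',\qquad v(r,z)\le\int|\partial_zv(r,z')|\,dz'.$$
Multiplying and integrating gives $\int_{r>1/2}v^2\,r\,dx\le2(\int|\nabla v|\,r\,dx)^2$. Taking $v=p^{3/2}$ and using Cauchy–Schwarz twice, we get for $p\ge0$
$$\int_{r>1/2}p^2\,r\,dx\le C\Big(\int p\,r\,dx\Big)\Big(\int|\nabla p|^2\,r\,dx\Big)^{1/2}.\tag{3.1}$$

Fix $t\le T$ and let $A=\|\eta(t/2)\|_\infty$, so that $\eta\le A$ at later times. For $\tau\in[t/2,3t/4]$ and $b>0$ put
$$p=\big(\eta(\tau)-b(\tau-t/2)\big)_+,\qquad Y=\int p^2\,r\,dx,\qquad\mathcal D=\int(|\nabla p|^2+bp)\,r\,dx.$$
By (2.6), $Y'\le-2\mathcal D$. The region $r\le\frac12$ lies outside $B$, so (3.1) and (H) give $Y\le C\mathcal D^{3/2}/b+At^{3/4}$.

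As long as $Y>2At^{3/4}$, we therefore have $(Y^{1/3})'\le-cb^{2/3}$. Also $Y(t/2)\le A$. Choosing $b=C_1A^{1/2}t^{-3/2}$ with $C_1$ large forces $Y(\tau)\le2At^{3/4}$ at some $\tau\le3t/4$.

Apply (2.7) from that time with $\lambda=bt+1/t$. Since $(\eta(\tau)-\lambda)_+\le tp^2$, we get
$$t\|\eta(t)\|_\infty\le C_1(At)^{1/2}+1+Ct^{1/4}At.$$
Thus $\mathcal K(t)=t\|\eta(t)\|_\infty$ satisfies $\mathcal K(t)\le C+\frac12\mathcal K(t/2)$. Now iterate. The remainder $2^{-i}\mathcal K(2^{-i}t)$ tends to zero, because $\mathcal K(t)\le Ct^{-1/2}$ by (2.7). ∎

## 4. Sharp comparison and the lower bound on the energy

For $V>0$ let
$$M(V,t)=\sup_{|A|=V}\int_A\rho\,d\xi,\qquad M_g(V,t)=1-e^{-V/4\pi t},\qquad N=M-M_g .$$
Here $|A|$ denotes the measure of $A$ for $d\xi$. The function $M$ is concave in $V$, and $M_V$ is the decreasing rearrangement of $\rho$. The function $M_g$ corresponds to $g_t$ and solves $\partial_tM_g=4\pi V\partial_V^2M_g$.

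**Lemma 3.** *Under (H), $\int_0^\infty N_+\,dV\le CtD$ and $E\ge E_0-CD$.*

*Proof.* **Step 1: a differential inequality.** The function $M$ is locally Lipschitz in $t$, and $M_V$ is locally Lipschitz in $V>0$. By analyticity, the critical set of $\eta(\cdot,t)$ is null. Together with Sard's theorem, this shows that almost every $V$ equals $V(\lambda)=|A_\lambda|$ for a regular value $\lambda$, where $A_\lambda=\{\eta>\lambda\}$.

For such $\lambda$ put $P=\int_{\eta=\lambda}r^k\,d\mathcal H^1(x)$. The coarea formula gives
$$-\frac1{M_{VV}}=\int_{\eta=\lambda}\frac{r^k}{|\nabla\eta|}\,d\mathcal H^1.$$
The set $A_\lambda$ attains the supremum defining $M$. Hence, by (2.6) and Cauchy–Schwarz, for a.e. $(V,t)$,
$$\partial_tM=\int_{A_\lambda}\partial_t\eta\,r^kdx=-\int_{\eta=\lambda}|\nabla\eta|\,r^kd\mathcal H^1-2k\int(\eta(0,z)-\lambda)_+dz\le P^2M_{VV}.$$
Consequently
$$\partial_tN\le4\pi VN_{VV}+\Pi,\qquad\Pi:=(4\pi V-P^2)_+|M_{VV}|.\tag{4.1}$$

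**Step 2: the isoperimetric defect.** We claim that
$$\int_0^\infty\Pi\,dV=\int_0^\infty(4\pi V(\lambda)-P^2)_+\,d\lambda\le Ck(\mu+\sigma).\tag{4.2}$$
For $k=0$ this is the isoperimetric inequality.

For $k=1$ we use the metric $r^2|dx|^2$, whose curvature is $r^{-4}$ and whose area element is $r\,d\xi$. Bol's inequality [Os] says that a simply connected domain with area $\mathsf A$, perimeter $\mathsf P$ and curvature at most $K_0$ satisfies $\mathsf P^2\ge4\pi\mathsf A-K_0\mathsf A^2$. With $K_0=2$, it holds for every piecewise smooth subset of $\{|\xi|<2\ell\}$. Indeed, the right side is increasing for such small areas, so we may fill the holes of each component and sum.

Let $V_o=|A_\lambda\setminus B|$. Choose $\ell'\in(\ell,2\ell)$ so that the curve $|\xi|=\ell'$ is transversal to $\partial A_\lambda$ and meets $A_\lambda$ in length at most $CV_o/\ell$. Apply Bol's inequality to $A_\lambda\cap\{|\xi|<\ell'\}$. With $\mathsf A=\int_{A_\lambda\cap B}r\,d\xi\le C\ell^2$, we obtain
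$$(P+CV_o/\ell)^2\ge4\pi\mathsf A-2\mathsf A^2,\qquad\text{hence}\qquad P^2\ge4\pi\mathsf A-2\mathsf A^2-CV_o.$$
On $B$ we have $r\ge1+y-y^2$. Also $|A|^2\le2\pi\int_A|\xi|^2d\xi$ for every set $A$. Therefore
$$(4\pi V-P^2)_+\le C\Big(V_o+\int_{A_\lambda\cap B}(|\xi|^2+|a_1|)\,d\xi+\Big|\int_{A_\lambda\cap B}(y-a_1)\,d\xi\Big|\Big).$$

Integrate in $\lambda$. By (2.10), the first two terms give at most $C(\mu+t)$. For the last term, note that $y-a_1$ has zero integral over $\{g^a>\lambda\}$. By the layer-cake formula, that term gives at most $\int|y-a_1||\rho_c-g^a|\le\sqrt t\,\delta$. This proves (4.2).

**Step 3: integration.** On each component $(V_1,V_2)$ of $\{N>0\}$,
$$\int_{V_1}^{V_2}VN_{VV}\,dV=\big[VN_V-N\big]_{V_1}^{V_2}\le0 .$$
Also $N_+\le e^{-V/4\pi t}$, so $\int N_+\,dV\to0$ as $t\to0$. By (4.1) and (4.2),
$$\int N_+\,dV\le Ck\int_0^t(\mu+\sigma)\,d\tau\le CtD.\tag{4.3}$$
This is the first assertion.

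Next, $N_+/V\le C/t$ by Lemma 2. Multiplying (4.1) by $N_+/(4\pi V)$ gives
$$\frac d{dt}\int\frac{N_+^2}{8\pi V}\,dV+\int(\partial_VN_+)^2\,dV\le\frac{Ck}t(\mu+\sigma).$$
By (4.3), $\int N_+^2\,dV/V\le CD\to0$ as $t\to0$. Hence
$$\int_0^t\!\!\int(\partial_VN_+)^2\,dV\,d\tau\le CD.\tag{4.4}$$

**Step 4: dissipation.** Let $\bar M=M_g+N_+\ge M$. By concavity,
$$\|\rho\|_2^2=\int M_V^2=\int M|M_{VV}|\le\int\bar M|M_{VV}|=\int\bar M_VM_V.$$
By Cauchy–Schwarz and an integration by parts,
$$\|\rho\|_2^2\le\int\bar M_V^2\le\frac1{8\pi t}+\frac C{t^2}\int N_+\,dV+\int(\partial_VN_+)^2\,dV .\tag{4.5}$$
The first inequality in (4.3) and Fubini's theorem give $\int_0^t\tau^{-2}\int N_+\,dV\,d\tau\le CD$.

The dissipation is $-E'=\int(1+2ky)\rho^2\,d\xi$. Since $\int(y-a_1)(g^a)^2=0$, Lemma 2, (2.10) and (2.11) give
$$\Big|\int y\rho^2\,d\xi\Big|\le\frac Ct(\mu+\sqrt t\,\delta).$$
Integrate $E'-E_0'$ in time, using these bounds, (4.4), (4.5) and Lemma 1. This gives $E-E_0\ge-CD$. ∎

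## 5. The upper bound on the energy

For a kernel $\mathcal T(\xi,\xi')$ write $[\mathcal T]=\iint\mathcal T\rho_c(\xi)\rho_c(\xi')\,d\xi\,d\xi'$. With $\xi=a+\sqrt tX$ and $\xi'=a+\sqrt tX'$, put
$$I=-\log|X-X'|,\qquad\vartheta=\frac{(y-y')^2}{|\xi-\xi'|^2},\qquad\bar y=\frac{y+y'}2,\qquad d=|\xi|+|\xi'|.$$
Then $[I]=W(f)$.

### Three averaging rules

Since $f\le C$ and $\delta\le1$,
$$\int(1+|I|)(\langle X\rangle+\langle X'\rangle)^2(f+G)(X')\,dX'\le C\langle X\rangle^3.$$
Moreover, kernels that are odd under $(X,X')\mapsto(-X,-X')$ have zero integral against $G\otimes G$. Hence
$$[d^2(1+|I|)]\le Ct,\qquad[\bar y\mathcal T]=a_1[\mathcal T]+O(\sqrt t\,\delta)\quad\text{for }\mathcal T\in\{1,I,\vartheta\},\tag{5.1}$$
and $[\mathcal T]=O(1)$ for these three kernels.

Suppose next that $H(\xi,\xi')$ is harmonic in each variable, with bounded second derivatives, in a fixed neighbourhood of the origin. Then
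$$[H]=m_c^2H(a,a)+O(t\delta).\tag{5.2}$$
To see this, expand $H$ at $(a,a)$. The linear terms integrate to zero by the definition of $a$. The remainder is $O(t|X|^2+t|X'|^2)$. By the mean value property, its integral vanishes if $f$ is replaced by $G1_{|X|<2L}$, and this replacement costs $O(t\delta)$.

### The core energy and the far field

**Lemma 4.** *Under (H) there is $\beta=\Lambda^k(1+o(1))$ such that*
$$[K]=\Lambda m_c^2+W(f)+\beta m_ca_1+O(\sigma).\tag{5.3}$$
*Moreover,*
$$\iint_{B^c\times B^c}K\rho\rho=o(1)\mu,\qquad0\le4\pi E-[K]\le CL\mu,\tag{5.4}$$
$$\Psi(\xi):=\int K(\xi,\xi')\rho_c(\xi')\,d\xi'\le\log_+\frac1{|\xi|}+C(1+k|y|)\qquad\text{for }\xi\notin B.\tag{5.5}$$

*Proof of (5.3).* For $k=0$ we have $K=\Lambda+I+H$, where
$$H=\tfrac12\log\frac{(r+r')^2+(z-z')^2}4 .\tag{5.6}$$
This function is harmonic in each variable, and $H(a,a)=\log(1+a_1)$. So (5.2) gives (5.3).

For $k=1$ we have $r=\sqrt{1+2y}$ and $r-r'=2(y-y')/(r+r')$. On $B\times B$ this gives
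$$\tfrac12\log\tfrac1s+c_1=\Lambda+I+\bar y(1+\vartheta)+O(d^2),$$
$$\sqrt{rr'}\,\big(1+\tfrac3{16}s\big)=1+\bar y+P_2+O(d^3),\qquad P_2=\tfrac14yy'-\tfrac38(y^2+y'^2)+\tfrac3{16}|\xi-\xi'|^2 .$$
Since $\Lambda d\le1$, (2.3) yields
$$K=\Lambda+I+\bar y(\Lambda+I+1+\vartheta)+\Lambda P_2+O\big(d^2(1+|I|)\big).\tag{5.7}$$
The integral of $P_2$ against $g_t\otimes g_t$ is $-\frac38\cdot4t+\frac3{16}\cdot8t=0$. Hence $\Lambda[P_2]=O(Lt\delta+L|a|^2)=O(\sigma)$. Now (5.1) gives (5.3) with $\beta=\Lambda m_c+O(1)$.

*Proof of (5.4).* By (2.2),
$$K\le CL(1+|y|)(1+|y'|)+(rr')^{k/2}\log_+\frac t{|x-x'|}.$$
Since $\omega\le Cr^k/t$, the integral of the last term against $\omega(x')\,dx'$ is at most $Ct(1+|y|)$. Thus the first integral in (5.4) is at most $C\mu(L\mu+t)$. The same bound shows that the integral over $B^c\times\mathbb R^2$ is at most $CL\mu$, which gives the second estimate.

*Proof of (5.5).* Let $\xi\notin B$ and $\xi'\in B$. If $r\ge8$ then $s\ge1$. If $r\le8$ then $|\xi-\xi'|\le C|x-x'|$. In both cases (2.2) gives the first inequality in
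$$F_k(s)\le C+\log_+\frac1{|\xi-\xi'|}\le C+\log_+\frac1{|\xi|}+1_{|\xi'|\ge\ell/2}\,\log_+\frac\ell{|\xi-\xi'|}.$$
The second follows from the triangle inequality.

By (2.10), the mass of $\rho_c$ in $\{|\xi'|\ge\ell/2\}$ is at most $CL^{-2}$. Also $\log_+(\ell/|\cdot|)\le\log L+\log_+(\sqrt t/|\cdot|)$. By Lemma 2, the last term therefore has bounded integral against $\rho_c$. Finally, $(rr')^{k/2}\le1+Ck(|y|+\ell)$ and $(|y|+\ell)\log_+(1/|\xi|)\le2$. This proves (5.5). ∎

### The energy controls the deficits

Let $f^*$ be the symmetric decreasing rearrangement of $f$, and let $M_f(V)$ be its mass in the centred disc of area $V$. Put $M_G(V)=1-e^{-V/4\pi}$ and $V_L=\pi L^2$. By Riesz's rearrangement inequality, $\mathcal R:=W(f^*)-W(f)\ge0$.

**Lemma 5.** *Under (H),*
$$|E-E_0|+\mathcal R+\int_0^{V_L}\frac{|M_f-M_G|}{1+V}\,dV+n\log L+L^kj\le CD .$$

*Proof.* By Newton's theorem,
$$W(f^*)=\frac12\int_0^{V_L}M_f^2\,\frac{dV}V-m_c^2\log L .$$
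The same formula holds for $G$, with mass $1$, up to an error $O(t^2)$. Since $M_f(V)\le M(tV,t)$, Lemma 3 gives
$$\int_0^\infty(M_f-M_G)_+\,dV\le CD.\tag{5.8}$$
As $M_f+M_G\le CV$, it follows that
$$W(f^*)-W(G)\le-S+(1-m_c^2)\log L+CD,\qquad S:=\frac12\int_0^{V_L}(M_G^2-M_f^2)_+\frac{dV}V .\tag{5.9}$$

We have $M_G/V\ge c/(1+V)$. For $V\ge12\pi L$ we have $M_G^2-M_f^2\ge n-2t^3$. Hence
$$S\ge c\int_0^{V_L}\frac{(M_G-M_f)_+}{1+V}\,dV,\qquad S\ge\tfrac13n\log L-t^2.\tag{5.10}$$

Now decompose
$$4\pi E=[K]+2\int_{B^c}\Psi\rho+\iint_{B^c\times B^c}K\rho\rho .$$
Put $\Lambda'=\Lambda-\log L=\log(1/\ell)+c_k$, and note that $(1-m_c^2)\Lambda'=2n\Lambda'+o(1)\mu$. Inserting (5.3), (5.4), (5.9) and the impulse identity (2.9), we get
$$\begin{aligned}4\pi(E-E_0)+\mathcal R+S\le{}&(1-m)\Big(\frac\beta{k+1}-2\Lambda'\Big)+\int_{B^c}(2\Psi-2\Lambda'-\beta y)\rho\\&+o(1)\mu+CD.\end{aligned}$$
The first term on the right is nonpositive. We claim that, outside $B$,
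$$2\Psi-2\Lambda'-\beta y\le C-cL^k|y|.$$
By (5.5) and $|\xi|\ge\ell$, the left side is at most $C+Ck|y|-\beta y$. This proves the claim when $y\ge-L^{-k}$, which is always the case for $k=0$. In the remaining case $k=1$ and $-\frac12<y<-1/L$. There the left side is at most $2\log L+C-2\Lambda'+\beta/2\le-\Lambda$, so the claim holds again.

Consequently
$$4\pi(E-E_0)+\mathcal R+S+cL^kj\le Cn+o(1)(n+j)+CD.$$
By (5.10), the terms $Cn+o(1)(n+j)$ can be absorbed on the left if $t_0$ is small. The lemma follows from $E-E_0\ge-CD$, (5.8) and (5.10). ∎

## 6. From the deficits to the profile

**Lemma 6.** *Under (H), $\delta\le C\sqrt D$.*

*Proof.* **Step 1: $f^*$ is close to $G$.** Let $U=M_f-M_G$. For $V\le V_L-1$ put $\theta=\sqrt D(1+V)^5\le1$. By concavity,
$$M_f'(V)\ge\frac{M_f(V+\theta)-M_f(V)}\theta\ge(1-\theta)M_G'(V)-\frac{|U(V)|+|U(V+\theta)|}\theta .$$
This bounds $(U')_-$ for $V\le V_L-1$. For larger $V$ we use $(U')_-\le M_G'$. The map $V\mapsto V+\theta$ has derivative at least $1$, so Lemma 5 gives
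$$\int_0^\infty(1+V)^4(U')_-\,dV\le C\sqrt D+\frac C{\sqrt D}\int_0^{V_L}\frac{|U|}{1+V}\,dV\le C\sqrt D.$$
Since $U(V_L)\le e^{-L^2/4}$, an integration by parts gives
$$\int_0^{V_L}(1+V)^4U'\,dV\le t^2+CL^8D\le C\sqrt D.$$
Finally, $U'\le0$ for $V>V_L$. Using $|U'|=U'+2(U')_-$, we conclude that
$$\int\langle X\rangle^8|f^*-G|\,dX\le C\sqrt D.\tag{6.1}$$

**Step 2: splitting the kernel.** Let $v=f-f^*$ and $\mathcal X=\int\langle X\rangle^4|v|\,dX$. By (H) and (6.1), $\mathcal X\le C$. It remains to prove that $\mathcal X\le C\sqrt D$.

For $\kappa\ge1$ let
$$J(X)=\kappa\log(1+|X|^2/\kappa),\qquad\mathcal J(f)=\int f\,(J*f).$$
Constants below do not depend on $\kappa$. Riesz's inequality for the positive decreasing kernel $\frac12\log(1+\kappa/|X|^2)$ reads
$$\mathcal J(f)-\mathcal J(f^*)\le2\kappa\mathcal R.$$
The left side equals $2Q+\mathcal J(v)$, where $Q=\int\Phi v$ and $\Phi=J*f^*$.

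We have $\int v=0$, $\int Xv=0$ and $|\nabla^4J|\le C/\kappa$. Subtracting first-order Taylor polynomials in each of the two variables gives $|\mathcal J(v)|\le C\mathcal X^2/\kappa$. By Lemma 5,
$$Q\le C\kappa D+C\mathcal X^2/\kappa.\tag{6.2}$$

**Step 3: $Q$ controls $\mathcal X$.** Regard the radial function $\Phi$ as a function of $V=\pi|X|^2$. We have $\Delta J=4(1+|X|^2/\kappa)^{-2}\ge4\langle X\rangle^{-4}$. So $\Delta\Phi\ge0$ everywhere and, by (6.1), $\Delta\Phi\ge c$ on the unit disc. The divergence theorem gives
$$\Phi'(V)\ge\frac c{1+V}.\tag{6.3}$$

Let $V_\lambda=|\{f>\lambda\}|$, and let $\Sigma_\lambda$ be the symmetric difference of $\{f>\lambda\}$ and $\{f^*>\lambda\}$. These two sets have equal area, so
$$Q=\int_0^{\|f\|_\infty}Q_\lambda\,d\lambda,\qquad Q_\lambda=\int_{\Sigma_\lambda}|\Phi(V)-\Phi(V_\lambda)|\,dX .$$

Split $\Sigma_\lambda$ into two parts, noting that $V,V_\lambda\le CL^2$ on it.

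* Where $|V-V_\lambda|>1$, the integrand is at least $cL^{-2}$ by (6.3), while $\langle X\rangle^4\le CL^4$.
* Let $b$ be the area of the rest. On at least half of it $|V-V_\lambda|\ge b/4$, so $Q_\lambda\ge cb^2/(1+V_\lambda)$.

Hence
$$\int_{\Sigma_\lambda}\langle X\rangle^4dX\le C(1+V_\lambda)^{5/2}Q_\lambda^{1/2}+CL^6Q_\lambda .$$
By (6.1) and $f\le C$, we have $\int_0^{\|f\|_\infty}(1+V_\lambda)^5d\lambda\le C$. Integrating in $\lambda$ and using Cauchy–Schwarz,
$$\mathcal X\le C\sqrt Q+CL^6Q.\tag{6.4}$$

**Step 4: two choices of $\kappa$.** First take $\kappa=L^7$ in (6.2) and (6.4). Since $\mathcal X\le C$, the terms containing $\mathcal X$ on the right can be absorbed. This gives $\mathcal X\le CL^{7/2}\sqrt D$.

For a general $\kappa$ we now obtain
$$\mathcal X\le C\sqrt{\kappa D}+C\kappa^{-1/2}\mathcal X+C\kappa L^{13}D.$$
Taking $\kappa$ to be a large absolute constant gives $\mathcal X\le C\sqrt D$. ∎

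## 7. Proof of the profile estimate

Assume (H). Lemma 6 gives
$$\sigma\le Ch\sqrt D+h^2\le\tfrac1{16}D+Ch^2.$$
For $k=0$ we have $D=\sigma$, so $D\le Ch^2$.

For $k=1$, Lemma 5 gives $\mu\le CD/\log L\le\frac1{16}D$. Hence
$$D(t)\le\tfrac1{16}D(t)+\tfrac18\int_0^tD(\tau)\frac{d\tau}\tau+Ct .$$
The quantity $A(t)=\sup_{\tau\le t}\tau^{-1/2}D(\tau)$ is finite and satisfies $A\le\frac5{16}A+C\sqrt t$. Thus $D\le Ct=Ch^2$.

In both cases, Lemmas 5 and 6 now give
$$\mu+|E-E_0|\le Ch^2,\qquad\delta\le Ch\qquad\text{on }(0,T].\tag{7.1}$$
If $t_0$ is small, this improves both inequalities in (H) by a factor $2$. By Lemma 1 and continuity, (H) and (7.1) hold on all of $(0,t_0]$, for every $R>0$.

By (2.10) and (7.1),
$$\|\rho-g_t\|_{L^1(d\xi)}\le\mu+\delta+C|a|/\sqrt t\le Ch.$$
Returning to the variable $x$ costs
$$\int_\Omega|r^kg_t(\xi)-g_t(r-1,\zeta)|\,dx\le Ck\sqrt t.$$
Since $h=\varepsilon^{2-k}$, this proves (1.2) with $\varepsilon_0=\sqrt{t_0}$.

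## 8. Proof of the speed laws

Let $\phi=q(r)\chi(z-Z)$. Differentiating (2.8) gives
$$Z'\int q\chi'\omega=R\int(u\cdot\nabla\phi)\,\omega+\int\Big(\Delta\phi-\frac kr\partial_r\phi\Big)\omega .$$
The factor $\Delta\phi-\frac kr\partial_r\phi$ is bounded and vanishes on $B$. Also $\int q\chi'\omega=m_c(1+ka_1/2)+O(\mu)=1+O(\mu)$. Therefore
$$(1+O(h^2))\,Z'=R\int(u\cdot\nabla\phi)\,\omega+O(h^2).\tag{8.1}$$

Write $u\cdot\nabla\phi=w\cdot\nabla\psi$ with $w=r^{-k}(\partial_z\phi,-\partial_r\phi)$, and let $w'=w(x')$. Symmetrizing in $x$ and $x'$ gives
$$4\pi\int(u\cdot\nabla\phi)\,\omega=\iint\mathcal T\,\omega(x)\omega(x')\,dx\,dx',$$
where
$$\mathcal T=(w\cdot\nabla_x+w'\cdot\nabla_{x'})K=kp_1K+2(rr')^{k/2}sF_k'(s)(p_2-p_1),$$
$$p_1=\frac12\Big(\frac{w_1}r+\frac{w_1'}{r'}\Big),\qquad p_2=\frac{(x-x')\cdot(w-w')}{|x-x'|^2}.$$
Both $p_1$ and $p_2$ are bounded. By (2.2) and (5.4),
$$4\pi\int(u\cdot\nabla\phi)\,\omega=[\mathcal T]+O(L^k\mu).\tag{8.2}$$

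**The dipole.** On $B$ we have $w=(1,0)$. So on $B\times B$, $\mathcal T=(\partial_r+\partial_{r'})H$ with $H$ as in (5.6). This kernel is harmonic in each variable and equals $1/(1+a_1)$ at $(a,a)$. By (5.2) and (7.1), $[\mathcal T]=1+O(t^2)$. Then (8.1) and (8.2) give
$$Z'=\frac R{4\pi}+O\big((1+R)t^2\big).$$
In the original units this is (1.3).

**The ring.** On $B$ we have $w=\big(\frac3{4r}+\frac r4,-\frac\zeta2\big)$. So on $B\times B$,
$$p_1=1-\tfrac32\bar y+O(d^2),\qquad p_2=-\tfrac12+\tfrac32\bar y\vartheta+O(d^2).$$
The weight $q$ was chosen so that the leading term of $p_2$ does not depend on the direction of $x-x'$. By (2.3) and (5.7),
$$\mathcal T=K+\tfrac32-\tfrac32\bar y(\Lambda+I+\vartheta)+O\big(d^2(L+|I|)\big).$$
Using (5.1), (5.4), (2.10) and (7.1), we find
$$[\mathcal T]=4\pi E_0+\tfrac32+O(tL)=\log\frac1{\sqrt t}+\frac32\log2+\frac{\gamma-1}2+O(tL).$$
With (8.1) and (8.2), this gives (1.4) in the original units. The theorem is proved. ∎
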